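\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{nott}[thm]{Notation}
\newtheorem{rem}[thm]{Remark}
\newtheorem{pr}[thm]{Example}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Af}{\mathbb{A}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\oh}{\mathcal{O}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\KK}{\mathbf{K}}
\newcommand{\sK}{\mathcal{K}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\RG}{\mathsf{R}\Gamma}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Map}{Map}
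\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Torsion Galois representations with good reduction]{Torsion Galois representations with good reduction via $K$--theory and root stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be a ring of $S$--integers in a number field and let $p$ be a prime. We prove that a finite $p$--primary Galois module unramified over $R[1/p]$ occurs in the \'etale cohomology of a smooth proper stack over $R$, provided that its Jordan--H\"older factors come from the $p$--adic cohomology of smooth projective $R$--schemes. The extensions between the factors may be arbitrarily ramified at $p$, and no auxiliary bad prime is introduced. In particular, for every $p$, every finite $p$--extension of $\QQ(\mu_p)$ unramified outside $p$ is cut out by a smooth proper stack over $\ZZ$.
\end{abstract}

\maketitle
\tableofcontents

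\section{Introduction}

Let $p$ be a prime, let $F$ be a number field, and let $R$ be the ring of $S$--integers of $F$ for a finite, possibly empty, set of primes $S$. Write $G_F$ for the absolute Galois group of $F$, and $\Gamma=\pi_1(\Spec R[1/p])$ for its largest quotient unramified outside $S$, $p$ and $\infty$. Ramification bounds show that certain torsion representations of $\Gamma$ do not occur, in a given cohomological degree, in spaces with good reduction. This paper is about the converse question: which of them occur in \emph{some} degree?

For a finite $\ZZ/p^n\ZZ[\Gamma]$--module $T$ we consider two ways of occurring:
\begin{enumerate}[(a)]
\item\label{open} (open) $T$ is a subquotient of $\HH^i_{\text{\'et}}(U_{\Fb},\ZZ/p^n\ZZ)$, where $U$ is the complement of a relative simple normal crossings divisor in a smooth projective $R$--scheme.
\item\label{proper} (proper) $T$ is a subquotient of $\HH^i_{\text{\'et}}(\mathcal{X}_{\Fb},\ZZ/p^n\ZZ)$, where $\mathcal{X}$ is a smooth proper algebraic stack over $R$ with finite diagonalizable stabilizers, whose coarse space is a smooth projective $R$--scheme.
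\end{enumerate}

Call a simple $\FF_p[\Gamma]$--module \emph{pure over $R$} if it is a Jordan--H\"older factor of $L/pL$ for a stable lattice $L\subseteq \HH^j_{\text{\'et}}(X_{\Fb},\QQ_p)$, with $X$ a smooth projective $R$--scheme. The modules $\FF_p(j)$ are examples. We prove that any representation assembled from pure modules has good reduction.

\begin{thm}[Theorem~\ref{thm:conclusion}]\label{thm:main}
Let $T$ be a finite $\ZZ/p^n\ZZ[\Gamma]$--module whose Jordan--H\"older factors are pure over $R$. Then $T$ satisfies \textup{(\ref{open})} and \textup{(\ref{proper})}.
\end{thm}

\begin{cor}\label{cor:prop}
Let $F$ be any number field and $p$ any prime. Let $E/F(\mu_p)$ be a finite $p$--extension that is Galois over $F$ and unramified outside $p$ and $\infty$. Then $E$ is the splitting field of a subquotient of $\HH^i_{\text{\rm\'et}}(\mathcal{X}_{\Fb},\ZZ/p\ZZ)$, for some $i$ and some smooth proper stack $\mathcal{X}$ over $\oh_F$.
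\end{cor}

\begin{cor}\label{cor:gl2}
Let $R=\ZZ[1/\ell_1\cdots\ell_r]$, where $r\geq 1$ and the $\ell_j$ are primes different from $p$. Let $T$ be a finite $\ZZ/p^n\ZZ[\Gamma]$--module whose irreducible constituents over $\overline{\FF}_p$ are characters or odd two--dimensional representations. Then $T$ satisfies \textup{(\ref{open})} and \textup{(\ref{proper})}.
\end{cor}

Most of what is known about good reduction at all primes is negative. Fontaine \cite{Fontaine,Fontaine2} and Abrashkin \cite{Abrashkin} bounded the ramification of torsion cohomology in small degrees. They deduced that there are no nonzero abelian schemes over $\ZZ$, and that smooth proper $\ZZ$--schemes have no off--diagonal Hodge numbers in degrees at most $3$. Bounds for arbitrary weights or degrees were obtained by Caruso--Liu \cite{CarusoLiu} and by \v{C}oupek \cite{Coupek}. They grow with the degree, so by themselves they exclude no fixed representation.

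Over a $p$--adic field, every mod $p$ representation indeed has a crystalline lift, by Emerton--Gee \cite[Theorem~6.4.4]{EmertonGee}. The global problem is of a different nature. A variety chosen for its behavior at $p$, for instance by Bertini's theorem, has uncontrolled bad reduction elsewhere, and constructions of smooth proper schemes over $\ZZ$ are scarce (see \cite{Schroer,BMP}).

The closest positive result known to us concerns Ihara's question \cite{AndersonIhara}. It asks whether the pro--$p$ fundamental group of $\PP^1\setminus\{0,1,\infty\}$ cuts out the maximal pro--$p$ extension of $\QQ(\mu_p)$ unramified outside $p$. The answer is yes for odd regular $p$, by Sharifi \cite{Sharifi} together with Brown \cite{Brown}. For $F=\QQ$ and these primes, Corollary~\ref{cor:prop} should be viewed as a geometric form of their result. Our argument is independent of it. It applies to irregular primes, to $p=2$, to every number field, and to Jordan--H\"older factors other than Tate twists.

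The proof uses finite diagrams of smooth projective $R$--schemes, and it has three ingredients.

First, the Quillen--Lichtenbaum theorem represents a Galois cohomology class by a class in algebraic $K$--theory of high degree. In high degrees this $K$--theory does not change when $p$ is inverted, which is why no local condition appears. The class is then trivialized on a diagram of Grassmann bundles. A Grassmann bundle is always smooth, unlike an algebraic cycle, so no resolution of singularities is needed. This realizes extensions in the mod $p$ \emph{topological $K$--theory} of a diagram. The use of $K$--theory to produce Galois cohomology classes goes back to Soul\'e \cite{Soule} and Dwyer--Friedlander \cite{DF}. For a realization of such classes in relative cohomology over a field, see Scholl \cite{SchollExt}.

Second, we must pass from $K$--theory to cohomology. Chern classes would lose factorials. We use the Eilenberg--Moore theorem instead, to show that the Galois action on the cohomology of all diagrams controls the action on their $p$--adic homotopy types. This is a higher analogue of Beilinson's description of the unipotent fundamental group \cite[\S3]{DG}.

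Third, we convert a diagram into an open scheme, and the open scheme into a root stack.

The result stops short of a full converse to the ramification bounds in two respects. We do not know whether every simple $\FF_p[\Gamma]$--module is pure. We also cannot replace the stack in (\ref{proper}) by a scheme. In addition, the method gives no useful bound on the degree $i$.

Section~\ref{sec:prelim} fixes notation and states the results on $K$--theory that we use. Section~\ref{sec:coh} contains the second and third ingredients. Section~\ref{sec:ext} contains the first, followed by the proof of Theorem~\ref{thm:main} and some examples.

\section{Preliminaries}\label{sec:prelim}

Fix $\Fb\subseteq\CC$ and put $\Lambda=\ZZ/p^n\ZZ$. For a scheme or stack $X$ over $R$, we write $\HH^*(X,\Lambda)$ and $\RG(X,\Lambda)$ for the \'etale cohomology of $X_{\Fb}$ with its Galois action. Limits, colimits and fibers of spaces, spectra and complexes are taken in the $\infty$--categorical sense.

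\subsection{Good pairs and root stacks}

A \emph{good pair} $(\overline{W},A)$ consists of a smooth projective $R$--scheme $\overline{W}$, not necessarily connected, and a union $A$ of $R$--smooth divisors with normal crossings relative to $R$.

\begin{deff}
A finite $\Lambda[\Gamma]$--module is \emph{geometric} if it satisfies (\ref{open}), that is, if it is a subquotient of $\HH^i(\overline{W}\setminus A,\Lambda)$ for some good pair and some $i$.
\end{deff}

\begin{lem}\label{lem:closure}
Geometric modules are stable under subquotients, Tate twists and finite direct sums.
\end{lem}

\begin{proof}
Let $U=\overline{W}\setminus A$ and $m\geq1$. The module $\HH^i(U,\Lambda)(-m)$ is a summand both of $\HH^{i+2m}(U\times\PP^m,\Lambda)$ and of $\HH^{i+2m-1}(U\times(\Af^m\setminus 0),\Lambda)$. Both schemes come from good pairs. Tate twists of $\Lambda$ are periodic, so this gives stability under twists.

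Now take $m$ with $\Lambda(m)\simeq\Lambda$. As $2m$ and $2m-1$ are coprime, a geometric module occurs in every sufficiently large degree. Direct sums are then obtained from disjoint unions.
\end{proof}

The next lemma is a standard property of root stacks; compare \cite{CSST}.

\begin{lem}\label{lem:root}
Condition \textup{(\ref{open})} implies condition \textup{(\ref{proper})}.
\end{lem}

\begin{proof}
Let $(\overline{W},A)$ be a good pair and $j:U\to\overline{W}$ the complement of $A$. Let $q_m:\mathcal{X}_m\to\overline{W}$ be the fiber product of the $p^m$--th root stacks along the smooth divisors making up $A$ \cite{Cadman}. \'Etale locally on $\overline{W}$ it has the form $[\Af^r/\mu_{p^m}^r]\times\Af^s$. So it is smooth and proper over $R$, with finite diagonalizable stabilizers and coarse space $\overline{W}$.

Consider a geometric point of $\overline{W}_{\Fb}$ lying on $r$ branches of $A$. The stalk of $\mathsf{R}^kq_{m*}\Lambda$ there is $\HH^k(\mu_{p^m}^r,\Lambda)$. The stalk of $\mathsf{R}^kj_*\Lambda$ is $\HH^k(\ZZ_p(1)^r,\Lambda)$, which is the colimit of these groups. Hence $\colim_m\HH^i(\mathcal{X}_m,\Lambda)=\HH^i(U,\Lambda)$. The target is finite, so it is a quotient of one of the terms.
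\end{proof}

\subsection{Finite presheaves}

Let $\V$ be the category of connected smooth projective $R$--schemes. A presheaf of spaces on $\V$ is \emph{finite} if it is obtained from representable presheaves by iterated finite colimits. Finite presheaves are compact objects.

A product of two representables is a finite coproduct of representables, so finite presheaves are stable under products. Constant presheaves on finite complexes are finite, because $\Spec R$ is the final object of $\V$. Consequently, finite pointed presheaves are stable under wedges, smash products and cofibers.

The functor $X\mapsto X(\CC)$ extends by colimits to a functor $D\mapsto D(\CC)$. It preserves finite products and sends finite presheaves to finite complexes. Contravariant functors on $\V$ are extended by limits, and for pointed presheaves we use the reduced version. This defines, for instance, $\RG(D,\Lambda)$. For finite $D$, the groups $\HH^i(D,\Lambda)$ are finite $\Gamma$--modules by smooth and proper base change.

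\begin{lem}\label{lem:poset}
Let $i\mapsto X_i$ be a functor from a small $\infty$--category $I$ to $\V$. Every map from a finite presheaf $D$ to the presheaf $\colim_IX_i$ factors through $\colim_{j\in J}X_j$, for some finite poset $J$ with a functor $J\to I$. In particular, $D$ is a retract of a colimit of representables indexed by a finite poset.
\end{lem}

\begin{proof}
The colimit over $I$ is the filtered colimit of the colimits over the finite simplicial subsets of $I$. Since $D$ is compact, the map factors through one of these. Every finite simplicial set receives a cofinal map from the nerve of a finite poset \cite[4.2.3.16]{HTT}. For the last claim, write $D$ as a colimit of representables and factor its identity map.
\end{proof}

\subsection{$K$--theory}

Write $K(X)$ for the algebraic $K$--theory spectrum and $\KK(X)$ for its $K(1)$--localization at $p$. Write $KU_p$ for $p$--completed periodic complex $K$--theory. We use the following known results.

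\begin{thm}\label{thm:K}
Let $X\in\V$.
\begin{enumerate}[\rm(1)]
\item\label{K1} On the small \'etale site of a scheme of finite type over $\ZZ[1/p]$ or over $\Fb$, the presheaf $\KK/p^n$ is a hypersheaf. Its homotopy sheaves are $\Lambda(j)$ in degree $2j$ and zero in odd degrees. Over $\Fb$, the map from the constant sheaf on $\KK(\Fb)/p^n$ is an isomorphism on homotopy sheaves.
\item\label{K2} The natural multiplicative map $K(X_{\Fb})\to KU^{X(\CC)}$, which sends a vector bundle to the underlying topological bundle, induces an equivalence $\KK(X_{\Fb})\simeq KU_p^{X(\CC)}$.
\item\label{K3} The map $K(X)/p\to\KK(X[1/p])/p$ is an isomorphism on $\pi_m$ for all large $m$.
\end{enumerate}
\end{thm}

Parts (\ref{K1}) and (\ref{K2}) are due to Thomason \cite{Thomason}, with the rigidity theorem of Gabber \cite{Gabber}. For $p=2$ in the presence of real places, see \cite{RO,CM}. For (\ref{K3}), the map $K(X[1/p])/p\to\KK(X[1/p])/p$ is an isomorphism in large degrees by the Quillen--Lichtenbaum theorem, a consequence of the work of Voevodsky and Rost \cite{Voevodsky,RO,CM}. By localization, the fiber of $K(X)/p\to K(X[1/p])/p$ is the mod $p$ $K$--theory of the fibers of $X$ at the primes above $p$. These are smooth over finite fields, so their mod $p$ $K$--groups vanish above their dimension, by Geisser--Levine \cite{GL}.

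Self--maps of $KU_p$ are determined up to homotopy by their effect on homotopy groups \cite{MST}. Hence $\sigma\in G_F$ acts on $\KK(\Fb)\simeq KU_p$, up to homotopy, as the Adams operation $\psi^{\chi(\sigma)}$, where $\chi$ is the cyclotomic character.

\begin{nott}
Let $D$ be a finite pointed presheaf. Extending by limits, we obtain spectra $K(D)$ and $\KK(D_B)$ for $R$--algebras $B$. Let $\sK_D$ be the \'etale hypersheaf $B\mapsto\KK(D_B)/p$ on $\Spec R[1/p]$. By Theorem~\ref{thm:K}(\ref{K1}) and smooth and proper base change, its homotopy sheaves are finite and locally constant. We identify them with the $\Gamma$--modules $\pi_m(\KK(D_{\Fb})/p)$, and we put
$$\kappa(D)=\pi_0(\KK(D_{\Fb})/p).$$
Let $N\subseteq\Gamma$ be the closed normal subgroup of elements acting trivially on $\kappa(D)$ for all $D$.
\end{nott}

By Theorem~\ref{thm:K}(\ref{K2}), $\kappa(D)$ is the reduced mod $p$ topological $K$--theory of $D(\CC)$. In particular it is killed by $p$. Multiplication by the Bott element gives $\pi_{m+2}\sK_D\simeq(\pi_m\sK_D)(1)$. So $\pi_m\sK_D$ depends only on $m$ modulo $2(p-1)$. It equals $\kappa(\Sigma^mD)$ for $m\geq0$, and therefore $N$ acts trivially on $\pi_m\sK_D$ for all $m\in\ZZ$.

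For the Moore space $M^m=S^m\cup_pe^{m+1}$ we have
\begin{equation}\label{eq:moore}
K(M^m\wedge D)=\Sigma^{-m-1}K(D)/p,\qquad \sK_{M^m\wedge D}=\Sigma^{-m-1}\sK_D/p.
\end{equation}

\section{Cohomology and homotopy types of finite presheaves}\label{sec:coh}

The goal of this section is to show that every finite $\Lambda[\Gamma/N]$--module is geometric. We begin with cohomology.

\begin{prop}\label{prop:diagram}
For every finite presheaf $D$ and every $k$, the module $\HH^k(D,\Lambda)$ is geometric.
\end{prop}

\begin{proof}
Since $\HH^k(D,\Lambda)$ is a summand of $\HH^{k+1}(D\times S^1,\Lambda)$, we may assume $k\geq1$. By Lemma~\ref{lem:poset} we may assume that $D=\colim_{j\in J}X_j$ for a nonempty finite poset $J$, with maps $X_i\to X_j$ for $i\leq j$. We omit the coefficients $\Lambda$.

\smallskip
\emph{Step 1: replacing the diagram by a closed subset of an affine space.} We use a form of Jouanolou's device. Choose closed embeddings $X_j\subseteq\PP(V_j)$, with $V_j$ free of rank at least $2$. Put $P_j=\PP(V_j\otimes V_j^\vee)$. It contains the Segre subscheme $\PP(V_j)\times\PP(V_j^\vee)$ and the hyperplane $A_j=\{\mathrm{tr}=0\}$. The maps $X_i\to X_j\subseteq\PP(V_j)$ define closed embeddings
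$$\overline{Y}_i:=X_i\times\prod_{j\geq i}\PP(V_j^\vee)\times\prod_{j\not\geq i}P_j\;\hookrightarrow\;\prod_{j\in J}P_j.$$
For $i\leq i'$ we have $\overline{Y}_i\subseteq\overline{Y}_{i'}$, compatibly with $X_i\to X_{i'}$. In each fiber of $\overline{Y}_i\to X_i$, the divisor $A_j$ cuts out a hyperplane in the $j$--th factor. Hence the $A_j$ induce a relative normal crossings divisor on $\overline{Y}_i$, whose complement is a fibration in affine spaces over $X_i$.

For incomparable indices, the intersection $\overline{Y}_i\cap\overline{Y}_{i'}$ may be singular. We add one more factor to separate them. Let $P_0$ be the projective space whose coordinates are indexed by the nonempty chains in $J$. Let $A_0\subseteq P_0$ be the hyperplane on which the coordinates sum to zero. For a nonempty subset $c\subseteq J$, let $T_c\subseteq P_0$ be the coordinate subspace spanned by the chains containing $c$. It is transversal to $A_0$, and it is empty unless $c$ is a chain.

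Put $P=P_0\times\prod_jP_j$ and $\overline{Z}_i=T_{\{i\}}\times\overline{Y}_i$. Then $\bigcap_{i\in c}\overline{Z}_i$ equals $T_c\times\overline{Y}_{\min c}$ if $c$ is a chain, and is empty otherwise. Let $\Af\subseteq P$ be the affine space obtained by removing $A_0$ and all $A_j$. Let $Z=\Af\cap\bigcup_i\overline{Z}_i$. Descent for finite closed covers and homotopy invariance give
$$\RG(Z)\simeq\lim_{c}\RG(X_{\min c})\simeq\RG(D),$$
where $c$ runs over the nonempty chains. The second equivalence is the Bousfield--Kan formula. Since $k\geq1$, we obtain $\HH^k(D)\simeq\HH^{k+1}(\Af,Z)$.

\smallskip
\emph{Step 2: making $Z$ a divisor.} Near any point of $P$ there are \'etale coordinates over $R$ in which the $\overline{Z}_i$ through that point are coordinate subspaces. They can be chosen so that the boundary divisors through the point are given by further coordinates, not involved in the equations of the $\overline{Z}_i$. Indeed, the relevant indices $i$ form a chain $c$. The corresponding $\overline{Y}_i$ are smooth and nested, the $T_{\{i\}}$ are coordinate subspaces, and the boundary is transversal to $T_c\times\overline{Y}_{\min c}$.

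Blow up the strict transforms of the $\overline{Z}_i$ one after another, in any order. In the standard charts of the blow--up of a coordinate subspace, the exceptional divisor and the strict transforms of coordinate subspaces are again coordinate subspaces or empty. So all the centers are smooth over $R$.

The result is a good pair $(\overline{W},A\cup B)$. Here $A$ is the preimage of $P\setminus\Af$, $B$ is the preimage of $\bigcup_i\overline{Z}_i$, and $A$ and $B$ have no common component. Put $W=\overline{W}\setminus A$, and keep the letter $B$ for $B\cap W$. The map $W\to\Af$ is proper and is an isomorphism outside $Z$. Thus $\HH^{k+1}(\Af,Z)\simeq\HH^{k+1}(W,B)$.

\smallskip
\emph{Step 3: removing $B$.} Write $B=B_1\cup B'$, where $B_1$ is one of the smooth divisors making up $B$ and $B'$ is the union of the others. Let $t$ be the coordinate on $\PP^1$. Blow up $\overline{W}\times\PP^1$ along $B_1\times\{0\}$. Then remove the preimage of $A$, the divisor $\{t=\infty\}$, and the strict transform of $\{t=0\}$. Call the result $W_1$, and let $B_1'$ be the preimage of $B'$. The pair $(W_1,B_1')$ is of the same kind as $(W,B)$, with one divisor fewer in the second entry.

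The scheme $W_1$ is the union of $W\times\mathbb{G}_m$ and a smooth divisor, along which $t$ vanishes to order one. This divisor is an $\Af^1$--bundle over $B_1$ and is transversal to $B_1'$. The Gysin triangle therefore reads
$$\RG(W_1,B_1')\to\RG(W,B')\oplus\RG(W,B')(-1)[-1]\to\RG(B_1,B_1\cap B')(-1)[-1].$$
The second summand in the middle is given by cup product with the Kummer class of $t$. The residue map vanishes on the first summand, and is restriction to $B_1$ on the second, up to sign. Hence $\RG(W,B)(-1)[-1]$ is a summand of $\RG(W_1,B_1')$.

Repeating this step, we find that a Tate twist of $\HH^{k+1}(W,B)$ is geometric. Lemma~\ref{lem:closure} finishes the proof.
\end{proof}

We now turn to homotopy types. A space is \emph{$p$--finite} if it has finitely many components and each component has finitely many nonzero homotopy groups, all of them finite $p$--groups. For a finite presheaf $D$, consider the functor on $p$--finite spaces
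$$Y\;\longmapsto\;\lim_{X\to D}\,\{\text{sections of the constant \'etale sheaf $Y$ on $X_{\Fb}$}\}.$$
It preserves finite limits, so it has the form $\Map(\widehat{D},-)$ for a pro--object $\widehat{D}$ in $p$--finite spaces. The group $G_F$ acts on $\widehat{D}$. The comparison theorem of Artin--Mazur \cite[\S12]{AM} gives a map $\iota:D(\CC)\to\widehat{D}$ such that
\begin{equation}\label{eq:AM}
\iota^*:\Map(\widehat{D},Y)\xrightarrow{\ \sim\ }\Map(D(\CC),Y)\quad\text{for every $p$--finite $Y$.}
\end{equation}

Choose a finite simplicial set $L$ modelling $D(\CC)$, and give it the trivial Galois action. Let $\Pi_D=\pi_0(\widehat{D}^L)$. This is a profinite set with an action of $G_F$, and $\iota$ defines a point of it. We write $C(\Pi_D,\Lambda)$ for the module of continuous functions on it.

\begin{prop}\label{prop:EM}
The $G_F$--module $C(\Pi_D,\Lambda)$ is a filtered colimit of summands of modules $\HH^k(D',\Lambda)$, with $D'$ finite presheaves. In particular, the action on $\Pi_D$ factors through $\Gamma$.
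\end{prop}

\begin{proof}
The functor $Y\mapsto C^*(Y,\FF_p)$ carries finite limits of $p$--finite spaces to finite colimits of $E_\infty$--algebras. This is Dwyer's form of the Eilenberg--Moore theorem \cite{Dwyer}; see also \cite[\S2]{DAG}. It applies because a finite $p$--group acts nilpotently on any $\FF_p$--vector space.

It follows that $C^*(Y^L,\FF_p)$ is the tensor $L\otimes C^*(Y,\FF_p)$ in $E_\infty$--algebras. Geometric realizations of $E_\infty$--algebras are computed on underlying complexes. So the natural map
$$\colim_{[r]\in\Delta^{\mathrm{op}}}C^*(Y^{L_r},\Lambda)\longrightarrow C^*(Y^L,\Lambda)$$
is an equivalence for $\Lambda=\FF_p$, and then for $\Lambda=\ZZ/p^n\ZZ$ by d\'evissage. Pass to the filtered colimit over the terms $Y$ of $\widehat{D}$ and apply the K\"unneth formula. We obtain an equivariant equivalence
$$C^*(\widehat{D}^L,\Lambda)\simeq\colim_{[r]\in\Delta^{\mathrm{op}}}\RG(D^{L_r},\Lambda).$$

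The right side is the filtered colimit of its skeleta. The $m$--th skeleton is the cohomology complex of the presheaf of spectra $\mathrm{Tot}_m(\Sigma^\infty_+D^{L_\bullet})$. This is a finite limit of compact objects in a stable $\infty$--category, so it is compact. Every presheaf of spectra is an iterated filtered colimit of objects $\Sigma^{-k}\Sigma^\infty D'$ with $D'$ finite and pointed. A compact one is therefore a retract of such an object. Taking $\HH^0$ proves the claim.
\end{proof}

\begin{prop}\label{prop:geometric}
Every finite $\Lambda[\Gamma/N]$--module is geometric.
\end{prop}

\begin{proof}
Let $N_0\subseteq\Gamma$ be the subgroup acting trivially on $\HH^*(D,\FF_p)$ for all finite presheaves $D$. We prove that $N_0\subseteq N$, and that every finite $\Lambda[\Gamma/N_0]$--module is geometric.

Let $\sigma\in G_F$ map into $N_0$, and let $D$ be finite. By Proposition~\ref{prop:EM} for $\Lambda=\FF_p$, the element $\sigma$ acts trivially on $\Pi_D$. In particular it fixes the class of $\iota$. By (\ref{eq:AM}), it acts trivially on $\pi_0\Map(\widehat{D},Y)$ for every $p$--finite $Y$. Taking $D=\PP^1$ and $Y=K(\ZZ/p^r\ZZ,2)$ for all $r$, we get $\chi(\sigma)=1$. Hence $\sigma$ acts on $\KK(\Fb)/p$ by a map homotopic to the identity.

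Now let $Y=\tau_{\leq b}\Omega^\infty(\KK(\Fb)/p)$, which is a $p$--finite space. The presheaf $D$ is built in finitely many steps from schemes of finite cohomological dimension over $\Fb$. So Theorem~\ref{thm:K}(\ref{K1}) gives
$$\kappa(D_+)\simeq\pi_0\Map(\widehat{D},Y)\quad\text{for large $b$.}$$
Here $G_F$ acts on the right through its actions on both $\widehat{D}$ and $Y$. By the previous paragraph, $\sigma$ acts trivially. For pointed $D$, the module $\kappa(D)$ is a summand of $\kappa(D_+)$. This proves $N_0\subseteq N$.

Next let $T$ be a finite $\Lambda[\Gamma/N_0]$--module. By compactness, and using disjoint unions, there is a finite $D$ such that the action on $T$ factors through the image $G$ of $\Gamma$ in $\mathrm{Aut}\,\HH^*(D,\FF_p)$. Pullback on cohomology gives a continuous equivariant map to a finite set,
$$\Pi_D\longrightarrow\Hom(\HH^*(D,\FF_p),\HH^*(L,\FF_p)).$$
The image of $\iota$ is an isomorphism, so its orbit is a free $G$--set. This orbit lies in the image of $\Pi_D$. Pulling back the functions supported on it gives an embedding $\Lambda[G]\hookrightarrow C(\Pi_D,\Lambda)$.

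By Proposition~\ref{prop:EM}, the finite module $\Lambda[G]$ is then a subquotient of some $\HH^k(D',\Lambda)$. It is geometric by Proposition~\ref{prop:diagram}. Finally, $T$ is a quotient of a finite sum of copies of $\Lambda[G]$, and Lemma~\ref{lem:closure} applies.
\end{proof}

\section{Realization of extensions}\label{sec:ext}

It remains to show that $N$ is small. We will prove that it has no quotient of order $p$. The geometric input is a way of killing a topologically trivial class in algebraic $K$--theory.

For $X\in\V$, let $Q(X)$ be Quillen's $Q$--construction on vector bundles \cite{Quillen}. A morphism $V\to V'$ in $Q(X)$ consists of subbundles $V^0\subseteq V^1\subseteq V'$ and an isomorphism $V^1/V^0\simeq V$. The classifying spaces form a presheaf $BQ=\Omega^\infty\Sigma K$ on $\V$.

Let $\widetilde{Q}(X)$ be the category of pairs $(V,k)$ with $k\in\ZZ$. A morphism $(V,k)\to(V',k')$ is a morphism in $Q(X)$ such that $k'=k+\mathrm{rk}\,V^0$. Then $B\widetilde{Q}$ is the fiber of a map from $BQ$ to the constant presheaf $B\ZZ$.

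\begin{lem}\label{lem:grass}
Let $D$ be a finite presheaf, and let $\xi\in\pi_{-1}K(D_+)$ be represented by a map $D\to B\widetilde{Q}$. Suppose that the image of $\xi$ in $KU^1(D(\CC))$ is zero. Then there are a finite pointed presheaf $E$ and a map $u:D_+\to E$ such that $u(\CC)$ is null--homotopic and $\xi\in u^*\pi_{-1}K(E)$.
\end{lem}

\begin{proof}
The presheaf $B\widetilde{Q}$ is the colimit of the representables $X$ over the fibered category of triples $(X,V,k)$. By Lemma~\ref{lem:poset}, there is a diagram $(X_j,V_j,k_j)$ in this category, indexed by a finite poset $J$, such that our map factors through $E_0=\colim_JX_j$.

For a large integer $a$, put $V_j^a=\oh^a\oplus V_j\oplus\oh^a$. Let $Y_j\to X_j$ be the Grassmann bundle of subbundles of $V_j^a$ of rank $a+k_j$, and let $\mathcal{U}_j$ be the universal subbundle. Then $Y_j\in\V$.

An arrow $j\to j'$ consists of a map $f:X_j\to X_{j'}$ and a presentation $V_j\simeq V^1/V^0$ with $V^0\subseteq V^1\subseteq f^*V_{j'}$. Send a subbundle of $V_j^a$ to its preimage in $\oh^a\oplus V^1\oplus\oh^a\subseteq f^*V_{j'}^a$. This defines a map $Y_j\to Y_{j'}$, compatibly with composition. Put $E_1=\colim_JY_j$, and let $E$ be the cofiber of $E_{1+}\to E_{0+}$.

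In $Q(Y_j)$ there are morphisms
\begin{equation}\label{eq:zigzag}
V_j\longrightarrow V_j^a\longleftarrow 0,
\end{equation}
given by the subquotients $(\oh^a\oplus V_j)/\oh^a$ and $\mathcal{U}_j/\mathcal{U}_j$. Both are natural in $j$. They provide a null--homotopy of $E_1\to E_0\to BQ$. Hence $\xi$ is pulled back along the composite $u:D_+\to E_{0+}\to E$. To see that $u(\CC)$ is null, it suffices to lift $D(\CC)\to E_0(\CC)$ to $E_1(\CC)$ up to homotopy.

Let $\Phi$ be the homotopy fiber of the induced map $E_0(\CC)\to\Omega^\infty\Sigma KU$. It is a principal $(\ZZ\times BU)$--fibration over $E_0(\CC)$. Our null--homotopy gives a map $E_1(\CC)\to\Phi$ over $E_0(\CC)$, which we now describe over each $X_j(\CC)$.

Trivialize $\Phi$ over $X_j(\CC)$ by the morphism $0\to V_j$ given by the subquotient $0/0$. Together with (\ref{eq:zigzag}), this forms a loop in $BQ(Y_j)$. The loop compares the two morphisms $0\to V_j^a$ given by $\oh^a/\oh^a$ and by $\mathcal{U}_j/\mathcal{U}_j$. Its class in $\pi_1BQ(Y_j)=K_0(Y_j)$ is therefore $\pm([\mathcal{U}_j]-a)$. So on the fiber over a point of $X_j(\CC)$, our map is, up to sign and translation, the standard map from a Grassmannian to one component of $\ZZ\times BU$. Its connectivity tends to infinity with $a$.

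Grassmannians are connected, so the components singled out in this way are compatible. They define a section of the $\ZZ$--covering of $E_0(\CC)$ formed by the components of the fibers of $\Phi$. Let $\Phi^0\subseteq\Phi$ be the preimage of this section. The map $E_1(\CC)\to\Phi^0$ is the colimit of the finitely many maps
$$Y_j(\CC)\to\Phi^0\times_{E_0(\CC)}X_j(\CC).$$
Its connectivity thus exceeds the dimension of the finite complex $D(\CC)$ once $a$ is large.

By hypothesis, $D(\CC)\to E_0(\CC)$ lifts to $\Phi$. Translating the lift by an integer on each component of $D(\CC)$, we may assume that it lands in $\Phi^0$. It then lifts to $E_1(\CC)$.
\end{proof}

\begin{prop}\label{prop:efface}
Let $D$ be a finite pointed presheaf and let $m$ be sufficiently large. Let $\xi\in\pi_m(\sK_D(R[1/p]))$ be a class that vanishes \'etale locally. Then there are a finite pointed presheaf $C$ and a map of sheaves
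$$\sK_D\longrightarrow\Sigma^{m+2}\sK_C$$
that is injective on homotopy sheaves and sends $\xi$ to zero.
\end{prop}

\begin{proof}
Consider the fiber of $K(D)/p\to\sK_D(R[1/p])$. By Theorem~\ref{thm:K}(\ref{K3}), it is a finite limit of spectra whose homotopy vanishes in large degrees. So for large $m$, which we take to be at least $2$, the class $\xi$ comes from $\pi_m(K(D)/p)$. By (\ref{eq:moore}), this group is $\pi_{-1}K(D_1)$ with $D_1=M^m\wedge D$. Let $\xi_1:D_1\to BQ$ be a corresponding map.

The obstruction to lifting $\xi_1$ to $B\widetilde{Q}$ lies in $\HH^1(\colim_{\V^{\mathrm{op}}}D_1,\ZZ)$. It vanishes, because this colimit is a smash product with $M^m$ and so is simply connected. The image of $\xi_1$ in $KU^1(D_1(\CC))$ is the image of $\xi$ in the mod $p$ topological $K$--theory of $D(\CC)$. This is zero, since $\xi$ vanishes over $\Fb$. Thus Lemma~\ref{lem:grass} applies and gives $u:D_{1+}\to E$.

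Let $C$ be the cofiber of $u$. We have a fiber sequence
$$\sK_E\xrightarrow{\ u^*\ }\sK_{D_{1+}}\longrightarrow\Sigma\sK_C.$$
By Theorem~\ref{thm:K}(\ref{K2}), $u^*$ is zero on homotopy sheaves. So the second map is injective on homotopy sheaves. It kills the class of $\xi_1$, because that class is in the image of $u^*$.

Shift the second map by $m+1$ and precompose it with
$$\sK_D\to\sK_D/p=\Sigma^{m+1}\sK_{D_1}\to\Sigma^{m+1}\sK_{D_{1+}}.$$
This sends $\xi$ to the class of $\xi_1$. The first arrow is injective on homotopy sheaves because these are killed by $p$. The second arrow is the inclusion of a summand.
\end{proof}

We also need enough modules of the form $\kappa(D)$.

\begin{lem}\label{lem:free}
Every open subgroup of $\Gamma$ containing $N$ contains an open normal subgroup $\Gamma'\supseteq N$ of $\Gamma$ with the following properties.
\begin{enumerate}[\rm(1)]
\item The module $\FF_p[\Gamma/\Gamma']$ embeds into $\kappa(D)$ for some finite pointed $D$.
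\item If $p=2$, the fixed field of $\Gamma'$ is totally imaginary.
\end{enumerate}
\end{lem}

\begin{proof}
By compactness, and using wedges, we can take for $\Gamma'$ the kernel of the action on some $\kappa(D_0)$. For $p=2$, include in $D_0$ the constant presheaf on $\CC\PP^2$ as a wedge summand. The reduced $K$--theory of $\CC\PP^2$ has basis $x,x^2$, and $\psi^{-1}(x)=-x+x^2$. So every complex conjugation acts nontrivially on it modulo $2$. This gives (2).

For (1), Theorem~\ref{thm:K}(\ref{K2}) and the K\"unneth formula show that the external product is an equivariant equivalence
$$(\KK(D_{\Fb})/p)\otimes_{\KK(\Fb)}(\KK(D'_{\Fb})/p)\simeq(\KK((D\wedge D')_{\Fb})/p)/p.$$
Each factor on the left is a finite sum of shifts of $KU_p/p$. Hence $\kappa(D)\otimes_{\FF_p}\kappa(D')$ injects into $\pi_0$ of the right side. By (\ref{eq:moore}) and periodicity, this $\pi_0$ has the form $\kappa(D'')$. So the class of modules that embed into some $\kappa(D)$ is stable under tensor products. It is also stable under finite sums, and it contains $\FF_p=\kappa(S^0)$.

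The group $G=\Gamma/\Gamma'$ acts faithfully on $\kappa(D_0)$. So it has a free orbit in the dual $H^\vee$ of $H=\kappa(D_0)^{\oplus r}$ when $r$ is large. Every function on the finite set $H^\vee$ is polynomial. Hence $\FF_p[G]$ is a quotient of a finite sum of tensor powers of $H$. Being projective, it is a summand of this sum.
\end{proof}

\begin{prop}\label{prop:closed}
There is no nonzero continuous homomorphism $N\to\FF_p$.
\end{prop}

\begin{proof}
Let $\mathcal{F}$ be an \'etale sheaf of spectra, and let $\xi$ be a locally trivial element of $\pi_m$ of its global sections. The local null--homotopies of $\xi$, taken up to homotopy, form a torsor under $\pi_{m+1}\mathcal{F}$. Let $e(\xi)\in\HH^1(\pi_{m+1}\mathcal{F})$ be the class of this torsor. It is natural in $\mathcal{F}$, and it is the class detecting $\xi$ in filtration one of the descent spectral sequence.

Suppose that $\phi:N\to\FF_p$ is a nonzero continuous homomorphism. It extends to an open subgroup containing $N$. Choose $\Gamma'$ inside this subgroup, and $D$, as in Lemma~\ref{lem:free}. Put $G=\Gamma/\Gamma'$, and let $h\in\kappa(D)$ be the image of $1\in\FF_p[G]$. Choose a large $m$ such that $2(p-1)$ divides $m+1$. Then $\pi_{m+1}\sK_D\simeq\kappa(D)$.

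Let $q:\Spec R'\to\Spec R[1/p]$ be the finite \'etale cover corresponding to $\Gamma'$. The scheme $\Spec R'$ has $p$--cohomological dimension at most $2$. A differential leaving $\HH^1$ in the descent spectral sequence lands in some $\HH^s$ with $s\geq3$, so it is zero. Therefore the class $\phi\cdot h\in\HH^1(\Gamma',\kappa(D))$ equals $e(\xi')$ for some locally trivial $\xi'\in\pi_m(\sK_D(R'))$.

Let $\xi$ be the image of $\xi'$ under the trace map $q_*q^*\sK_D\to\sK_D$. It is locally trivial, and $e(\xi)\in\HH^1(\Gamma,\kappa(D))$ is the corestriction of $\phi\cdot h$. The restriction of $e(\xi)$ to $N$ is the homomorphism
$$\nu\longmapsto\sum_{g\in G}\phi(\tilde g^{-1}\nu\tilde g)\,gh,$$
where $\tilde g\in\Gamma$ lifts $g$. This homomorphism is nonzero, since the elements $gh$ are linearly independent.

On the other hand, Proposition~\ref{prop:efface} gives an injection $\kappa(D)\hookrightarrow\pi_{-1}\sK_C$ that kills $e(\xi)$. The group $N$ acts trivially on both modules, so this injection stays injective on $\HH^1(N,-)=\Hom(N,-)$. Hence $e(\xi)$ restricts to zero on $N$, a contradiction.
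\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:conclusion}
Let $T$ be a finite $\Lambda[\Gamma]$--module whose Jordan--H\"older factors are pure over $R$. Then $N$ acts trivially on $T$, and $T$ satisfies \textup{(\ref{open})} and \textup{(\ref{proper})}.
\end{thm}

\begin{proof}
By Proposition~\ref{prop:closed}, $N$ has no nontrivial pro--$p$ quotient.

Let $X\in\V$. The finitely generated $\ZZ_p$--module $\pi_m\KK(X_{\Fb})$ carries a continuous action of $\Gamma$, by Theorem~\ref{thm:K} applied for all $n$. Its reduction modulo $p$ embeds into $\pi_m\sK_{X_+}$, on which $N$ acts trivially. So $N$ acts on $\pi_m\KK(X_{\Fb})$ through a pro--$p$ group, and hence trivially.

The equivariant descent spectral sequence
$$\HH^s(X,\ZZ_p(j))\Longrightarrow\pi_{2j-s}\KK(X_{\Fb})$$
is the Atiyah--Hirzebruch spectral sequence of $X(\CC)$, so it degenerates after inverting $p$. Thus $N$ acts trivially on $\HH^s(X,\QQ_p)$ for all $s$. It therefore acts trivially on every simple module that is pure over $R$.

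It follows that $N$ acts on $T$ through a $p$--group, and hence trivially. Now (\ref{open}) is Proposition~\ref{prop:geometric}, and (\ref{proper}) follows from Lemma~\ref{lem:root}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:prop}]
Take $R=\oh_F$ and $T=\FF_p[\mathrm{Gal}(E/F)]$. The Jordan--H\"older factors of $T$ are Tate twists of $\FF_p$, and these come from projective spaces.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gl2}]
A simple $\FF_p[\Gamma]$--module occurs in $L/pL$ as soon as one of its constituents over $\overline{\FF}_p$ occurs in $L\otimes\overline{\FF}_p$. Let $M$ be a sufficiently large power of $\ell_1\cdots\ell_r$. A given character of $\Gamma$ comes from $\PP^s_{R[\mu_M]}$ for some $s$.

An odd irreducible two--dimensional representation of $\Gamma$ comes from a newform of weight at least $2$ and level dividing $M$, by Khare--Wintenberger and Kisin \cite{KW,Kisin}. Up to a Tate twist, it therefore comes from a Kuga--Sato variety of level $M$. This variety is smooth and projective over $\ZZ[1/M]=R$ \cite{Deligne,Scholl}. Tate twists are absorbed by products with projective spaces, so Theorem~\ref{thm:conclusion} applies.
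\end{proof}

\begin{rem}
The hypothesis of Theorem~\ref{thm:conclusion} is close to necessary. Suppose that $T$ satisfies (\ref{open}). The weight spectral sequence of the good pair shows that each Jordan--H\"older factor of $T$ occurs in $\HH^*(X,\FF_p)$ for some smooth projective $R$--scheme $X$. So the only modules satisfying (\ref{open}) that the theorem could miss are those with a factor occurring in the torsion of the cohomology of such schemes, but never in a lattice.
\end{rem}

\begin{pr}
Let $R=\ZZ$ and $p=2$. The maximal pro--$2$ quotient of $\Gamma$ is the free pro--$2$ product of $\ZZ_2$ and $\ZZ/2\ZZ$ \cite{Markshaitis}. So every finite $2$--group generated by one element and one involution is the image of $G_\QQ$ acting on a subquotient of the mod $2$ cohomology of a smooth proper stack over $\ZZ$.
\end{pr}

\begin{pr}
For odd $p$, the field $\QQ_p(\mu_p,p^{1/p})$ is used in \cite{Coupek} to separate the crystalline ramification bound from the semistable one. It is too ramified to be cut out by the first cohomology of a smooth proper $\ZZ_p$--scheme. By Corollary~\ref{cor:prop}, its global counterpart $\QQ(\mu_p,p^{1/p})$ is cut out, in some degree, by a stack with good reduction at every prime. The same is true of every layer of its $p$--class field tower.
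\end{pr}

\end{document}
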